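\documentclass[a4paper]{amsart}
\usepackage{amssymb, stmaryrd, hyperref}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix} #1 & #2 \\ #3 & #4 \end{smallmatrix}\right)}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{proposition}{Proposition}[section]
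\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem*{assumption}{Assumption}

\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\begin{document}

\title{Deformation spaces without geometric points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be any number field which is not totally real. We show that the unrestricted deformation space of a two-dimensional mod $p$ Galois representation of $F$ can have an irreducible component, of the expected dimension, with no geometric point at all: none of its points is de Rham at $p$, even up to twist, whatever weights, inertial types and slopes are allowed. So the density theorem of Gouv\^ea and Mazur fails over $F$, for the formal Zariski topology as well as the rigid one. After adding auxiliary primes, this happens for every residual representation with large image satisfying suitable local conditions, and we prove that such representations exist over every $F$.

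The main ingredient is local. In the deformation space of a generic non-split representation of $G_{\QQ_p}$, we show that the tangent directions of all the de Rham points lie on a cone of codimension two, much as for the torsion points of a formal torus.
\end{abstract}

\maketitle

\section{Tangent directions in formal spaces}

Let $k$ be a finite field of characteristic $p$, let $\cO = W(k)$, and let $R$ be a complete local Noetherian $\cO$-algebra with maximal ideal $\fm$ and residue field $k$. A \emph{point} of $R$ is a continuous $\cO$-algebra map $x$ from $R$ to the ring of integers of a finite extension of $\cO[\frac1p]$ in $\overline{\QQ}_p$. We write $t(x)$ for the image of $t \in R$. Loeffler \cite{loeffler} distinguishes the \emph{formal} Zariski topology on the set of points, defined by elements of $R$, from the finer \emph{rigid} Zariski topology, defined by analytic subsets of the generic fibre. Failure of density is a stronger statement in the former.

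We put $\ft(R) = \Hom_k(\fm/\fm^2, k)$. Each element of $\fm$ is a linear form on $\ft(R)$. This applies in particular to $p$, whose kernel is the usual tangent space of $R/p$.

\begin{definition}
Let $\|x\| = \max_{t \in \fm} |t(x)|$, and choose $s$ with $|s| = \|x\|$. The \emph{direction} of $x$ is the non-zero vector in $\ft(R) \otimes \overline{k}$ sending $t$ to the reduction of $t(x)/s$. It is well defined up to scalars.
\end{definition}

If $x$ factors through a quotient $R'$ of $R$, then its direction lies in $\ft(R') \otimes \overline{k}$. The following example shows how this can be used. Let $R = \cO\llbracket X_1, X_2 \rrbracket$, the space of characters of $\ZZ_p^2$. The locally algebraic characters are the points $X_i = \zeta_i (1+p)^{n_i} - 1$, with $\zeta_i \in \mu_{p^\infty}$ and $n_i \in \ZZ$, and they are formally Zariski-dense. However, their coordinates lie in $\QQ_p(\mu_{p^\infty})$, whose residue field is $\FF_p$, so their directions are all $\FF_p$-rational. If the reduction of $\lambda \in \cO$ has degree at least $3$ over $\FF_p$, the curve $X_1 = \lambda X_2 + \lambda^2 p$ therefore contains none of them.

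We shall see that the de Rham points of a two-dimensional Galois deformation space are constrained in the same way (Theorem \ref{local}), although that space has no weight map to a formal torus. Over $\QQ$, modular points are dense in deformation spaces \cite{gouvea-mazur, bockle}. Over fields which are not totally real this is expected to fail; see for instance the introduction of \cite{hernandez-schraen}. We prove that it does fail, in the formal topology, over every such field (Theorems \ref{global} and \ref{final}).

\section{Local deformation spaces}

Let $\omega$ be the mod $p$ cyclotomic character.

\begin{definition}
A representation $\overline\rho : G_{\QQ_p} \to \GL_2(k)$ is \emph{generic} if it is a twist of a non-split extension $\smat{\chi}{*}{0}{1}$, where $\chi = \omega^c$ on inertia, with $5 \le c \le p-6$ and $c \ne \frac{p-1}{2}$.
\end{definition}

This forces $p \ge 13$. In this section and the next, $\overline\rho$ is generic and $R$ is its deformation ring with some fixed determinant. Equivalently, $R$ is the deformation ring of the associated projective representation. It is a power series ring over $\cO$ in three variables, so $\dim \fm/\fm^2 = 4$.

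Let $G = \GL_2(\QQ_p)$, let $B$ be its upper triangular subgroup, and let $K = \GL_2(\ZZ_p)$. Let $H$ be the group of diagonal matrices with entries in $\mu_{p-1}$. Let $\alpha$ be the character $\diag(a,d) \mapsto \omega(a/d)$, and write $\xi^s$ for the Weyl conjugate of a character $\xi$ of the diagonal torus. We use the $p$-adic Langlands correspondence of Colmez \cite{colmez} in the following form.

\begin{theorem}[{\cite[\S 8]{paskunas13}, \cite[Proposition 4.14, Theorem 5.2, \S 6.1]{paskunas15}}] \label{pask}
There is a compact $R$-module $N$ with a commuting action of $G$, having a central character, with the following properties.
\begin{enumerate}
\item $N/\fm N$ is the Pontryagin dual of a smooth representation $\pi$, which is an extension of $\Ind_B^G \eta^s\alpha$ by $\Ind_B^G \eta$. Here $\eta$ is a smooth character with $\eta/\eta^s = \alpha^{1 \pm c}$ on $H$.
\item Let $\sigma$ be the $K$-socle of $\Ind_B^G \eta$. Some $z \in \fm$ acts injectively on $N$, and $N/zN$ is a projective envelope of $\sigma^\vee$ among compact $\cO\llbracket K \rrbracket$-modules with the given central character.
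\item For a point $x : R \to \cO'$, let $\Pi_x$ be the admissible Banach representation dual to $N \otimes_{R,x} \cO'$. If $\rho_x$ is de Rham with distinct Hodge--Tate weights, then $\Pi_x$ has non-zero locally algebraic vectors.
\end{enumerate}
The construction is compatible with extension of scalars and with twisting.
\end{theorem}

The sign in (1) depends on normalisations and does not matter. For either sign, $\sigma$ is a twist of $\Sym^i k^2$ with $4 \le i \le p-5$, and
\begin{equation} \label{gen}
\eta^s|_H \ne \eta\alpha^j|_H \quad \text{for } |j| \le 3.
\end{equation}

Let $K' = \{ g \in K : \det g \in \mu_{p-1}\}$, so that $K = K' \times (1 + p\ZZ_p)$. Then $P = N/zN$ is the projective envelope of $\sigma^\vee$ over $\cO\llbracket K' \rrbracket$. The map $P \to N/zN$ lifts to a surjection $\cO\llbracket z \rrbracket \hat\otimes P \to N$, which is injective because $N$ has no $z$-torsion. Thus $N$ is the projective envelope of $\sigma^\vee$ over $\cO\llbracket z \rrbracket \llbracket K' \rrbracket$.

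We shall restrict $N$ to two pro-$p$ subgroups $U$ of $\SL_2(\ZZ_p)$: the first congruence subgroup $K_1$, and the pro-$p$ Iwahori subgroup $J$. Note that $K'/K_1 = \Gamma := \GL_2(\FF_p)$, and that the Iwahori subgroup of $K'$ is $H \ltimes J$. Each $U$ is a $p$-valued group with an ordered basis $g_1, g_2, g_3$ of valuations $w_1, w_2, w_3$. In both cases $g_2 = \smat{1}{0}{p}{1}$ and $g_3 = \diag(1+p, (1+p)^{-1})$, and
\[
\begin{aligned}
U = K_1 &: \quad g_1 = \smat{1}{p}{0}{1}, & (w_i) &= (1,1,1); \\
U = J &: \quad g_1 = \smat{1}{1}{0}{1}, & (w_i) &= (\tfrac12, \tfrac12, 1).
\end{aligned}
\]
Put $\delta_i = g_i - 1$ and $\Lambda_U = \cO\llbracket z \rrbracket \llbracket U \rrbracket$. We filter $\Lambda_U$ by giving the monomial $p^a z^b \delta_1^{\nu_1}\delta_2^{\nu_2}\delta_3^{\nu_3}$ degree $a + b + \sum w_i\nu_i$. By Lazard \cite[III.2.3.3]{lazard} this is a ring filtration, and the monomials give a $k$-basis of $\gr \Lambda_U$. The classes $e, f, h$ of $\delta_1, \delta_2, \delta_3$ satisfy
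\begin{equation} \label{rels}
[h,e] = 2pe, \qquad [h,f] = -2pf, \qquad [e,f] = \begin{cases} ph & (U = K_1), \\ h & (U = J). \end{cases}
\end{equation}
The module $N$ is finite free over $\Lambda_U$, and we set $\Fil^j N = \Fil^j\Lambda_U \cdot N$.

\begin{lemma} \label{mult}
\begin{enumerate}
\item For $U = J$, the characters $\eta^{-1}$ and $(\eta^s)^{-1}$ of $H$ each occur at most once in $\pi^\vee/\Fil^{3/2}\pi^\vee$.
\item For $U = K_1$, the representation $\sigma^\vee$ occurs at most once in $\pi^\vee/\Fil^3\pi^\vee$.
\end{enumerate}
\end{lemma}

\begin{proof}
These quotients are dual to the subspaces of $\pi$ killed by $\Fil^{3/2}\Lambda_J$ and $\Fil^3\Lambda_{K_1}$. Under the Iwahori subgroup, $\Ind_B^G \xi$ is a direct sum $\pi^+ \oplus \pi^-$ of functions supported on the two cells, and each summand is a space of locally constant functions on $\ZZ_p$. On $\pi^+$ the element $g_2$ acts as translation by $1$. So the kernel of $\delta_2^3$ consists of the polynomial functions of degree at most $2$, on which $H$ acts by $\xi, \xi\alpha, \xi\alpha^2$. Likewise the kernel of $\delta_1^3 \in \Lambda_J$ on $\pi^-$ has characters $\xi^s, \xi^s\alpha^{-1}, \xi^s\alpha^{-2}$. Taking $\xi = \eta$ and $\xi = \eta^s\alpha$ gives the list $\eta\alpha^j$ ($-3 \le j \le 2$) and $\eta^s\alpha^j$ ($-2 \le j \le 3$). Now (1) follows from \eqref{gen}.

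As a representation of $K'$, $\Ind_B^G\xi$ is induced from $\pi^+$. The ideal $\Fil^3\Lambda_{K_1}$ is normalised by $K'$ and contains $\delta_2^3$. So the constituents of the subspace in (2) are among those of the principal series of $\Gamma$ induced from $\eta\alpha^j$ ($0 \le j \le 2$) and $\eta^s\alpha^j$ ($1 \le j \le 3$). The principal series induced from $\xi$ contains $\sigma$ only if $\xi \in \{\eta, \eta^s\}$, and then only once.
\end{proof}

The next two propositions describe the leading terms of the action of $R$ on $N$.

\begin{proposition} \label{iwahori}
Let $U = J$. There is a $\Lambda_J$-basis $n_1, n_2$ of $N$ such that
\[ t n_i \equiv s_i(t) n_i \bmod \Fil^{3/2} N \qquad (t \in \fm), \]
where each $s_i$ is an isomorphism from $\fm/\fm^2$ to the subspace $\langle p, z, ef, h \rangle$ of $\gr^1\Lambda_J$. Moreover $s_i(p) = p$ and $s_i(z) = z$.
\end{proposition}

\begin{proof}
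By Frobenius reciprocity, $\gr^0 N$ is the sum of the two characters $\eta^{-1}$ and $(\eta^s)^{-1}$. Lift a basis of it to $H$-eigenvectors $n_1, n_2$. The group $H$ acts on $e$ by $\alpha$, on $f$ by $\alpha^{-1}$, and trivially on $p, z, h$. By \eqref{gen}, the eigenspace in $\gr N$ for the character of $n_i$ is $k n_i$ in degree $0$, zero in degree $\frac12$, and $\langle p, z, ef, h\rangle n_i$ in degree $1$. An element $t \in \fm$ commutes with $H$ and is nilpotent on $\gr^0 N$, so $tn_i$ has the stated form. It follows that $\fm N \subseteq \Fil^1 N$ and $\fm^2 N \subseteq \Fil^2 N$, so $s_i$ factors through $\fm/\fm^2$.

The character of $n_i$ occurs in $N/(\fm N + \Fil^{3/2}N)$ with multiplicity $1 + \dim \operatorname{coker} s_i$. By Lemma \ref{mult}(1), $s_i$ is surjective. Both its source and its target have dimension $4$.
\end{proof}

\begin{proposition} \label{vertex}
Let $U = K_1$, and let $I_j = \{ t \in R : tN \subseteq \Fil^j N\}$.
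\begin{enumerate}
\item We have $I_2 \subseteq \fm^2$.
\item There are $y \in I_1$ and $u \in \fm$ such that $p, z, y, u$ generate $\fm$, and $u^2 = t_1 u + t_2$ for some $t_1 \in I_1$ and $t_2 \in I_2$.
\item Some element of $I_2$ induces multiplication by $\Omega = h^2 + 2ef + 2fe$ from $\gr^0 N$ to $\gr^2 N$.
\end{enumerate}
\end{proposition}

\begin{proof}
In the filtration of $\Lambda_J$, the elements $\delta_1, \delta_2, \delta_3$ of $\Lambda_{K_1}$ have degrees $\frac32, \frac12, 1$. So every monomial in $\Fil^2\Lambda_{K_1}$ other than $\delta_2^2$ lies in $\Fil^{3/2}\Lambda_J$. If $t \in I_2$, then $s_1(t)n_1$ therefore lies in the span of $f^2n_1$ and $f^2n_2$. This forces $s_1(t) = 0$, which proves (1).

Below, $\Hom$ is taken over $\cO\llbracket z\rrbracket\llbracket K'\rrbracket$, so that $\Hom(N,-)$ is exact. The reduction mod $\fm$ of the $R$-module $\Hom(N, N/\Fil^3N)$ is $\Hom(N, \pi^\vee/\Fil^3\pi^\vee)$. By Lemma \ref{mult}(2) this is spanned by the natural projection. Nakayama's lemma shows that $R \to \Hom(N, N/\Fil^3 N)$ is surjective. Writing $\overline P = \gr^0 N$, which is the projective envelope of $\sigma^\vee$ over $k[\Gamma]$, we obtain
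\[ I_j/I_{j+1} = \Hom_\Gamma(\overline P, \gr^j\Lambda_{K_1} \otimes_k \overline P) \qquad (j = 0,1,2). \]
The Casimir element $\Omega$ is $\Gamma$-invariant, so this gives (3).

For (2), twist so that $\sigma^\vee = \Sym^i$. The constituents of $\overline P$ are $\Sym^i$ (twice), $\Sym^{p-1-i} \otimes \det^i$ and $\Sym^{p-3-i} \otimes \det^{i+1}$. Hence $R/I_1 = \End_\Gamma(\overline P) \cong k[X]/(X^2)$. For $2 \le m \le p-3$ we have
\[ \mathfrak{sl}_2 \otimes \Sym^m = (\Sym^{m+2} \otimes {\det}^{-1}) \oplus \Sym^m \oplus (\Sym^{m-2} \otimes \det). \]
Since $4 \le i \le p-5$, it follows that $\sigma^\vee$ occurs exactly twice in $\mathfrak{sl}_2 \otimes \overline P$. This representation is projective and has $\sigma^\vee$ as a quotient. So it is the sum of $\overline P$ and a representation not involving $\sigma^\vee$. As $\gr^1\Lambda_{K_1} = kp \oplus kz \oplus \mathfrak{sl}_2(k)$, we conclude that $I_1/I_2$ is free of rank $3$ over $R/I_1$.

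Now $I_1/\fm^2$ is a hyperplane in $\fm/\fm^2$. It contains $p$ and $z$, which are independent by Proposition \ref{iwahori}. Complete them to a basis by some $y \in I_1$, and take any $u \in \fm \setminus I_1$. By (1) there is a surjection $I_1/(\fm I_1 + I_2) \to I_1/\fm^2$, and both sides have dimension $3$. Using $I_1^2 \subseteq I_2$, we get $\fm^2 = \fm I_1 + I_2 = uI_1 + I_2$.
\end{proof}

\section{De Rham points}

We say a point $x$ of $R$ is \emph{de Rham} if $\rho_x$ is a twist of a de Rham representation by a continuous character. We keep the coordinates $p, z, y, u$ of Proposition \ref{vertex}.

\begin{theorem} \label{local}
There are homogeneous polynomials $\Phi, \Psi \in k[X,Z,Y]$, monic in $X$ and of positive degree at most $p^5$, with the following property. For every de Rham point $x$ there is an element $\varpi \in \QQ_p(\mu_{p^\infty})$ such that $|p| \le |\varpi| \le \|x\|$ and
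\[ \Phi(\overline y, \overline z, \overline\varpi) = \Psi(\overline u, \overline z, \overline\varpi) = 0. \]
Here $\overline y, \overline u, \overline z, \overline\varpi$ are the reductions of $y(x)/s$, $u(x)/s$, $z(x)/s$, $\varpi/s$, for any $s$ with $|s| = \|x\|$.
\end{theorem}

The idea is that the coordinates of $x$ are eigenvalues of $R$ acting through a minimal $K$-type, and that to first order there are only finitely many minimal $K$-types. We enlarge the coefficient field of $x$ whenever necessary. Let $X_1, X_2, X_3$ be the standard basis of $\mathfrak{sl}_2$, so that $g_i \equiv 1 + pX_i \bmod p^2$ for $U = K_1$.

\begin{lemma} \label{types}
Let $x$ be de Rham. There are $U \in \{K_1, J\}$, a representation $V = \tau \otimes \Sym^m$ of $U$ with $\tau$ smooth and finite-dimensional, and a non-zero continuous $U$-equivariant map $\varphi : N \to V$ satisfying $\varphi(tn) = t(x)\varphi(n)$ for $t \in R$. We may arrange that one of the following holds, where $n \ge 1$ and $\zeta$ is a primitive $p^n$-th root of unity.
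\begin{itemize}
\item[(a)] $U = K_1$ and $\tau$ is trivial. We put $\varpi = p$.
\item[(b)] $U = K_1$, and $g_i^{p^{n-1}}$ acts on $\tau$ as the scalar $\zeta^{p^{n-1}\tr(\beta X_i)}$, for some $\beta \in \mathfrak{sl}_2(\FF_p)$ with $\det\beta \ne 0$. We put $\varpi = \zeta - 1$.
\item[(c)] $U = J$, the elements $g_1^{p^{n-1}}$ and $g_2^{p^{n-1}}$ act on $\tau$ as scalars of order $p$, and $g_3^{p^{n-1}}$ acts trivially. We put $\varpi^{1/2} = \zeta - 1$.
\end{itemize}
\end{lemma}

\begin{proof}
We first show that the Hodge--Tate weights are distinct. If not, Sen's theorem shows that the projective image of inertia under $\rho_x$ is finite. Its order is divisible by $p \ge 13$, so it is cyclic or dihedral, and the same holds for $\overline\rho$. But for generic $\overline\rho$ this image is non-abelian and has a cyclic quotient of order greater than $2$, a contradiction.

By Theorem \ref{pask}(3), a twist of $\Pi_x$ has non-zero locally algebraic vectors. It therefore contains the tensor product of an irreducible algebraic representation and an irreducible smooth representation $\pi_{\mathrm{sm}}$ (see \cite[\S 4.2]{emerton}). Twisting is invisible on $\SL_2(\ZZ_p)$, so we may assume that $\pi_{\mathrm{sm}}$ has minimal level among its twists. By \cite[\S\S 12.9, 13.1--13.3]{bushnell-henniart}, it then has a $K_1$-fixed vector, or contains a fundamental stratum which is split, unramified simple or ramified simple.

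A split or unramified simple stratum is a character of the $n$-th congruence subgroup modulo the next one. It is given by a matrix over $\FF_p$ with distinct eigenvalues, whose trace-zero part has non-zero determinant. A ramified simple stratum gives a character of the subgroup of $J$ of valuation $\ge n - \frac12$, trivial in valuation $\ge n$ and non-trivial on both root groups. In each case $U$ fixes the character under conjugation. So the corresponding vector generates a representation of $U$ as in (a), (b) or (c), and its dual $\tau$ is of the same kind. We have found an embedding $V^\vee \to \Pi_x$, and $\varphi$ is its transpose.
\end{proof}

We attach to each case a finite list of spaces $W$, each with three operators $\beta_1, \beta_2, \beta_3$.
\begin{itemize}
\item[(a)] The $p$ simple restricted $\mathfrak{sl}_2(\FF_p)$-modules, with $\beta_i = X_i$.
\item[(b)] The lines on which $\beta_i = \tr(\beta X_i)$, for $\beta \in \mathfrak{sl}_2(\FF_p)$ with $\det\beta \ne 0$.
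\item[(c)] The lines on which $\beta_1, \beta_2 \in \FF_p^\times$ and $\beta_3 = 0$.
\end{itemize}

\begin{lemma} \label{norm}
There is a norm on $V$ for which $\Fil^j\cO\llbracket U \rrbracket$ acts with operator norm at most $|\varpi|^j$, for all $j$. If $\overline V$ is the reduction of the unit ball, and $\beta_i$ is the operator on $\overline V$ induced by $\delta_i/\varpi^{w_i}$, then the composition factors of $\overline V \otimes \overline k$ belong to the corresponding list.
\end{lemma}

\begin{proof}
In case (a), use the standard lattice in $\Sym^m$. In the other cases $|p| < |\varpi|$. The eigenvalues of $g_i$ on $V$ are of the form $\zeta^a\lambda$ with $\lambda \in 1 + p\ZZ_p$, where $a \bmod p$ is determined by the action of $g_i^{p^{n-1}}$ on $\tau$. Hence the eigenvalues of $\delta_i/\varpi^{w_i}$ are integral. In case (b) they all reduce to $\tr(\beta X_i)$. In case (c) they reduce to a single element of $\FF_p^\times$ for $i = 1,2$. For $i = 3$ they reduce to $0$, since $|\zeta^p - 1| < |\zeta - 1|^2$.

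An operator with integral eigenvalues has bounded powers. So for any norm $\|\cdot\|_0$ on $V$ there is a constant $C$ such that $\Fil^j\cO\llbracket U\rrbracket$ acts with norm at most $C|\varpi|^j$ for all $j$. We take
\[ \|v\| = \sup \{ |\varpi|^{-j}\|\lambda v\|_0 : j \ge 0,\ \lambda \in \Fil^j\cO\llbracket U\rrbracket \}. \]
The $\beta_i$ then satisfy the relations \eqref{rels} with $p$ replaced by $0$. In case (b) they commute. In case (c), $\beta_3 = [\beta_1,\beta_2]$ is central and nilpotent, so it vanishes on each composition factor. In both cases the factors are lines, with the eigenvalues found above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
We first define the polynomials. Fix a $\Lambda_U$-basis $n_1, \dots, n_l$ of $N$. Here $l = 2p$ for $U = K_1$, and for $U = J$ we use the basis of Proposition \ref{iwahori}. If $t \in R$ satisfies $tN \subseteq \Fil^jN$, with $j \in \{1,2\}$, then $t$ is given by a matrix $M_t$ over $\Fil^j\Lambda_U$. For $W$ in one of our lists, take the image of $M_t$ over $\gr^j\Lambda_U$ and substitute
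\[ z \mapsto Z, \qquad (e,f,h) \mapsto (Y^{w_1}\beta_1, Y^{w_2}\beta_2, Y^{w_3}\beta_3), \qquad p \mapsto \begin{cases} Y & \text{in case (a),} \\ 0 & \text{otherwise.} \end{cases} \]
The result is an element $[t]_W$ of $\End(W^l) \otimes k[Z,Y]$, homogeneous of degree $j$. Put
\[ \Phi = \prod_W \det(X - [y]_W), \qquad \Psi = \prod_{\mathrm{(a),(b)}} \det(X^2 - X[t_1]_W - [t_2]_W) \prod_{\mathrm{(c)}} \det(X - [u]_W), \]
with $t_1, t_2$ as in Proposition \ref{vertex}. Their degrees are at most $4p(p^2 + p^3) + 2p^2 \le p^5$.

Now let $x$ be de Rham, with $U, V, \varphi, \varpi$ as above. Choose $s$ with $|s| = \max(|\varpi|, |z(x)|)$; we shall see that $|s| = \|x\|$. Letting $z$ act on $V$ as $z(x)$ makes $\varphi$ a $\Lambda_U$-linear map, and $\Fil^j\Lambda_U$ acts on $V$ with norm at most $|s|^j$. The vector $v = (\varphi(n_i)) \in V^l$ is non-zero, and we scale $\varphi$ so that it has norm $1$. It satisfies $M_t v = t(x)v$ for every $t \in R$. So if $tN \subseteq \Fil^jN$, then $|t(x)| \le |s|^j$, and $s^{-j}M_t$ acts on the non-zero vector $\overline v \in \overline V^l$ as the reduction of $t(x)/s^j$. Moreover $s^{-j}M_t$ preserves the filtration of $\overline V^l \otimes \overline k$ given by a composition series of $\overline V \otimes \overline k$. It acts on the graded pieces $W^l$ as $[t]_W(\overline z, \overline\varpi)$.

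In particular $|y(x)| \le |s|$. Also $|u(x)| \le |s|$: in case (c) this holds because $uN \subseteq \Fil^1N$, and in the other cases because $u^2 = t_1u + t_2$. Thus $\|x\| \le |s|$. The vector $\overline v$ is killed by $\overline y - s^{-1}M_y$. It is also killed by $\overline u^2 - \overline u s^{-1}M_{t_1} - s^{-2}M_{t_2}$ in cases (a) and (b), and by $\overline u - s^{-1}M_u$ in case (c). Taking determinants gives the two equations.

It remains to prove that $\|x\| \ge |s|$. This is clear in case (a), or if $|z(x)| \ge |\varpi|$, so we may take $s = \varpi$. In case (b), let $t$ be the element of Proposition \ref{vertex}(3). On each composition factor it acts as the value of $\Omega$, which is $-4\det\beta \ne 0$. So $|t(x)| = |s|^2$. Since $t \in \fm^2$, we get $\|x\| \ge |s|$. In case (c), choose $i$ such that the $i$-th component $\overline v_i$ of $\overline v$ is non-zero, and choose $t \in \fm$ with $s_i(t) = ef$. Then the reduction of $t(x)/s$ is an eigenvalue of the invertible operator $\beta_1\beta_2$, with eigenvector $\overline v_i$. Hence $|t(x)| = |s|$.
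\end{proof}

We now combine several places. The essential point is that the elements $\varpi$ for different places have $\FF_p$-rational ratios to first order, so that they contribute only one parameter between them.

\begin{corollary} \label{avoid}
Let $R_1, \dots, R_d$ be the deformation rings of $d$ generic representations over $k$, and let $R_p$ be their completed tensor product over $\cO$. Suppose that $[k : \FF_p] \ge 12d + 2$ and $0 \le g \le 2d-1$. Then there is a subspace $\cL^* \subset \ft(R_p)$ of dimension $g+1$, on which $p \ne 0$, such that $\cL^* \otimes \overline k$ contains the direction of no point all of whose components are de Rham.
\end{corollary}

\begin{proof}
The space $\ft(R_p)$ has dimension $3d+1$, with coordinates $\overline p$ and $\overline z_v, \overline y_v, \overline u_v$ for $1 \le v \le d$. Add a coordinate $Y$, and let $\mathcal{C}$ be the cone defined by
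\[ \prod_{a \in \FF_p}(\overline p - aY) = 0, \qquad \prod_{a \in \FF_p}\Phi_v(\overline y_v, \overline z_v, aY) = 0, \qquad \prod_{a \in \FF_p}\Psi_v(\overline u_v, \overline z_v, aY) = 0. \]
It is finite over the space with coordinates $Y, \overline z_1, \dots, \overline z_d$, so it has dimension $d+1$. Let $x = (x_v)$ have de Rham components, and let $\varpi$ be one of the $\varpi_v$ of largest absolute value. Then $p/\varpi$ and the $\varpi_v/\varpi$ are integral and reduce to elements of $\FF_p$. By Theorem \ref{local} and homogeneity, the direction of $x$ lifts to the point of $\mathcal{C}$ with $Y = \overline\varpi$.

By B\'ezout's theorem, any linear section of $\mathcal{C}$ has at most $p \cdot (p^6)^{2d} = p^{12d+1}$ geometric irreducible components. We choose $k$-linear forms $L_1, \dots, L_{3d-g}$ on $\ft(R_p)$ successively. We require that $L_i$ is not in the span of $\overline p, L_1, \dots, L_{i-1}$. We also require that it does not vanish identically on any component of $\mathcal{C} \cap \{L_1 = \dots = L_{i-1} = 0\}$ which is not contained in the $Y$-axis. This excludes at most $p^{12d+1} + 1 \le |k|$ proper subspaces, which cannot cover a $k$-vector space. Since $3d - g \ge d+1$, the final intersection lies in the $Y$-axis. Directions are non-zero, so we may take $\cL^*$ to be the common kernel of the $L_i$.
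\end{proof}

\section{Global deformation spaces}

Let $F$ be a number field of degree $d$, with $r_1$ real and $r_2$ complex places. Let $\overline r : G_F \to \PGL_2(k)$ be continuous, with adjoint representation $\Ad = \mathfrak{sl}_2(k)$. Let $S$ consist of the places above $p$ and $\infty$ and the places where $\overline r$ ramifies. Throughout this section we impose the following conditions.

\begin{assumption}
\begin{enumerate}
\item $F$ is not totally real, and $p$ splits completely in $F$.
\item The image of $\overline r$ contains $\PSL_2(k)$, and $[k : \FF_p] \ge 12d+2$.
\item For $v \mid p$, $\overline r|_{G_v}$ is the projectivisation of a generic representation.
\item For the other finite places $v \in S$, we have $H^2(G_v, \Ad) = 0$.
\end{enumerate}
\end{assumption}

For a finite set $T \supseteq S$, let $R_T$ be the universal ring for deformations of $\overline r$ unramified outside $T$, with no other conditions. It is an algebra over $R_p = \hat\otimes_{v \mid p} R_v$. A point of $R_T$ is \emph{geometric} if its restriction to each $R_v$ is de Rham. The expected relative dimension of $R_T$ is
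\[ g = 3d - \sum_{v \mid \infty} \dim H^0(G_v, \Ad). \]
The sum is at least $r_1 + 3r_2 = d + r_2$, so $0 \le g \le 2d - 1$. If $\overline r$ is odd at all real places, then $g = 2r_1 + 3r_2$.

Following Ramakrishna \cite{ramakrishna}, we call $\fq \notin S$ a \emph{Steinberg prime} if $N\fq \not\equiv \pm1 \bmod p$ and $\overline r(\mathrm{Frob}_\fq)$ is conjugate to $\diag(N\fq, 1)$. We fix such a conjugation. Any deformation of $\overline r|_{G_\fq}$ is then conjugate to one sending a Frobenius element and a tame generator to
\[ \begin{pmatrix} N\fq\,(1 + a_\fq) & 0 \\ 0 & 1 \end{pmatrix} \quad\text{and}\quad \begin{pmatrix} 1 & b_\fq \\ 0 & 1 \end{pmatrix}, \qquad\text{where } a_\fq b_\fq = 0. \]
This defines elements $a_\fq, b_\fq$ of the maximal ideal of $R_T$, with $b_\fq = 0$ if $\fq \notin T$. The element $b_\fq$ is defined up to a unit congruent to $1$. The linear forms $a_\fq, b_\fq$ are coordinates on the plane $H^1(G_\fq, \Ad)$.

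If $\phi \in H^1(G_F, \Ad(1))$ is unramified at $\fq$, let $\phi^-(\fq)$ be the lower left entry of $\phi(\mathrm{Frob}_\fq)$. Frobenius acts trivially on the lower root space of $\Ad(1)$, so this is well defined. The local Tate pairing is given by
\begin{equation} \label{tate}
\langle \kappa, \phi \rangle_\fq = c_\fq \, b_\fq(\kappa)\, \phi^-(\fq) \qquad (\kappa \in H^1(G_\fq, \Ad)),
\end{equation}
for some $c_\fq \in k^\times$.

For a finite set $Q$ of Steinberg primes, put
\[ R^Q = R_{S \cup Q}/(a_\fq : \fq \in Q). \]
The local conditions defining $R^Q$ are formally smooth. The kernel of $p$ on $\ft(R^Q)$ is the associated Selmer group. By the Greenberg--Wiles formula, its dimension exceeds that of the dual Selmer group by $g$. We say $Q$ is \emph{good} if the dual Selmer group is zero. In that case the usual obstruction theory \cite{ramakrishna} gives $R^Q \cong \cO\llbracket X_1, \dots, X_g \rrbracket$.

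\begin{lemma} \label{cheb}
Let $T \supseteq S$ be finite, and let $D \subset H^1(G_F, \Ad(1))$ be finite-dimensional. Given linear forms $\lambda$ on $\ft(R_T)$ and $\lambda'$ on $D$, there are infinitely many Steinberg primes $\fq \notin T$ such that $a_\fq = \lambda$ on $\ft(R_T)$ and $\phi^-(\fq) = \lambda'(\phi)$ for all $\phi \in D$.
\end{lemma}

\begin{proof}
Let $G'$ be the kernel of $(\overline r, \omega)$, and let $\Delta = G_F/G'$. This contains $\PSL_2(k) \times \{1\}$ as a normal subgroup of index prime to $p$. Hence $H^1(\Delta, \Ad) = H^1(\Delta, \Ad(1)) = 0$, by \cite[Lemma 2.48]{ddt}. As a representation of $\PSL_2(k)$ over $k$, $\Ad$ is absolutely irreducible and is not isomorphic to its other Frobenius twists. So $\Ad$ and $\Ad(1)$ are simple $\FF_p[\Delta]$-modules with endomorphism ring $k$. They are not isomorphic, since $\omega \ne 1$.

Let $\fm$ be the maximal ideal of $R_T$. The universal deformation mod $\fm^2$, the cyclotomic character mod $p^2$ and the classes in $D$ give $\Delta$-equivariant maps
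\[ G' \to \Ad \otimes_k \fm/\fm^2, \qquad G' \to \FF_p, \qquad G' \to \Hom_k(D, \Ad(1)). \]
The third is surjective because $H^1(\Delta, \Ad(1)) = 0$. Suppose the first is not surjective. Then some quotient of $R_T$ isomorphic to $k[\epsilon]$ or to $\cO/p^2$ carries a deformation factoring through $\Delta$. The first case contradicts $H^1(\Delta, \Ad) = 0$. The second is impossible because, for $p \ge 5$, a non-trivial unipotent element has no lift of order $p$ to $\PGL_2(\cO/p^2)$. The three targets have no simple constituent in common, so the image of $G'$ in their product is the product of the three images.

As $\omega$ is surjective and squares in $\PGL_2(k)$ lie in $\PSL_2(k)$, there is $\gamma_0 \in G_F$ with $\omega(\gamma_0) = 4$ and $\overline r(\gamma_0) = \diag(4,1)$. Let $\gamma \in G'$ have images $(M, 0, \psi)$. Replacing $\gamma_0$ by $\gamma\gamma_0$ multiplies the ratio of the eigenvalues mod $\fm^2$ by $1 + M_{11} - M_{22}$, and adds $\psi(\phi)$ to the value of each cocycle $\phi$. We can thus reach any prescribed values, and the Chebotarev density theorem finishes the proof.
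\end{proof}

\begin{lemma}[{cf.\ \cite{ramakrishna}}] \label{good}
Good sets exist.
\end{lemma}

\begin{proof}
Suppose $\phi \ne 0$ lies in the dual Selmer group for $Q$. Then the Selmer group contains some $\kappa \ne 0$. Choose $\fq$ with $a_\fq(\kappa) \ne 0$ and $\phi^-(\fq) \ne 0$. By \eqref{tate} and global reciprocity against $\phi$, allowing ramification at $\fq$ does not enlarge the Selmer group. Imposing $a_\fq = 0$ then lowers its dimension by one. So the dual Selmer group for $Q \cup \{\fq\}$ is smaller, and we repeat.
\end{proof}

\begin{lemma} \label{oneprime}
Let $Q$ and $\Sigma$ be disjoint finite sets of Steinberg primes, let $T \supseteq S \cup Q \cup \Sigma$ be finite, and let $\lambda$ be a linear form on $\ft(R_T)$. Fix classes $\kappa_v \in H^1(G_v, \Ad)$ for $v \mid p$ and for $v \in Q \cup \Sigma$, with $a_v(\kappa_v) = 0$ for $v \in Q$ and $b_v(\kappa_v) = 0$ for $v \in \Sigma$. Then there are a Steinberg prime $\fq \notin T$ and a class $\kappa \in H^1(G_F, \Ad)$ such that:
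\begin{itemize}
\item $a_\fq = \lambda$ on $\ft(R_T)$;
\item $\kappa$ is unramified outside $S \cup Q \cup \{\fq\}$, and $b_\fq(\kappa) \ne 0$;
\item $\kappa$ restricts to each of the $\kappa_v$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $D$ be the group of classes in $H^1(G_F, \Ad(1))$ which are unramified outside $S \cup Q \cup \Sigma$ and trivial at the places of $S$ prime to $p$. Apply Lemma \ref{cheb} with $\lambda'(\phi) = \sum_v \langle \kappa_v, \phi\rangle_v$. Choose a local class $\kappa_\fq$ with $b_\fq(\kappa_\fq) = -c_\fq^{-1}$. By \eqref{tate}, the family consisting of the $\kappa_v$ and $\kappa_\fq$ is orthogonal to $D$. By Poitou--Tate duality it comes from a global class, up to an unramified class at $\fq$.
\end{proof}

We can now move the tangent space at will. For good $Q$, let
\[ \iota : \ft(R^Q) \to \ft(R_p) \oplus k^Q \]
be given by restriction to $R_p$ and by the forms $b_\fq$, $\fq \in Q$. The same formula defines $\iota$ on $\ft(R^{Q'})$ for $Q' \supseteq Q$. The vectors of the target killed by $p$ are the families of local classes, at $p$ and at $Q$, allowed in Lemma \ref{oneprime}.

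\begin{proposition} \label{move}
Let $Q$ be good and $\cL = \ft(R^Q)$. Let $\lambda \ne 0$ be a linear form on $\cL$, and let $\xi \in \ft(R_p) \oplus k^Q$ be killed by $p$. Then there are a good set $Q' \supsetneq Q$ and an isomorphism $\cL \cong \ft(R^{Q'})$, under which the map $\iota$ on $\ft(R^{Q'})$ becomes $v \mapsto \iota(v) + \lambda(v)\xi$. Moreover, $b_\fq \ne 0$ on $\ft(R^{Q'})$ for each $\fq \in Q' \setminus Q$.
\end{proposition}

\begin{proof}
Lemma \ref{oneprime} gives no control over the number $a_\fq(\kappa)$. We deal with this by preparing one prime for each of its possible values.

For each $i \in k$, choose by that lemma a prime $\fq_i$ and a class $\kappa_i$, with $a_{\fq_i} = \lambda$ on $\cL$ and $\iota(\kappa_i) = \xi$. We take the $\fq_i$ distinct, and put $A_i = a_{\fq_i}(\kappa_i)$. Allowing ramification at $\fq_i$ enlarges $\cL$ to $\cL \oplus k\kappa_i$. If some $A_i$ is $-1$, we take $Q' = Q \cup \{\fq_i\}$, for which $\ft(R^{Q'}) = \{v + \lambda(v)\kappa_i : v \in \cL\}$.

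Otherwise, we can choose $\mu_i, \mu_i' \in k^\times$ with $\mu_i + \mu_i' = 1$ and $1 + A_i\mu_i + i\mu_i' \ne 0$. Put
\[ B_i = -(1 + A_i\mu_i)/\mu_i', \qquad C_i = -(1 + i\mu_i')/\mu_i. \]
The $\kappa_i$ are linearly independent modulo $\cL$, being ramified at different primes. So Lemma \ref{oneprime}, with $\Sigma = \{\fq_i\}_{i \in k}$, gives a prime $\fq'$ and a class $\kappa'$ such that $a_{\fq'} = \lambda$ on $\cL$, $\iota(\kappa') = \xi$, and
\[ a_{\fq_i}(\kappa') = B_i, \qquad a_{\fq'}(\kappa_i) = C_i \qquad \text{for all } i \in k. \]
Now take $i = a_{\fq'}(\kappa')$ and $Q' = Q \cup \{\fq_i, \fq'\}$. Then $\ft(R^{Q'})$ consists of the vectors $v + m\kappa_i + m'\kappa'$, with $v \in \cL$, satisfying
\[ \lambda(v) + A_im + B_im' = \lambda(v) + C_im + im' = 0. \]
The determinant of this system is $-(1 + A_i\mu_i + i\mu_i')/\mu_i\mu_i' \ne 0$. Its solution is $(m,m') = \lambda(v)(\mu_i, \mu_i')$.

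In both cases the assertions about $\iota$ and the $b_\fq$ follow from these formulae. The new Selmer group has dimension $g$, so $Q'$ is good.
\end{proof}

\begin{theorem} \label{global}
Under the above assumption, there are infinitely many finite sets $Q$ of Steinberg primes such that:
\begin{enumerate}
\item $R^Q \cong \cO\llbracket X_1, \dots, X_g \rrbracket$, and $\Spec R^Q$ is an irreducible component of $\Spec R_{S \cup Q}$;
\item $R^Q$ has no geometric points.
\end{enumerate}
For such $Q$, the geometric points of $R_{S \cup Q}$ are not dense in the formal Zariski topology.
\end{theorem}

\begin{proof}
Let $Q_0$ be good, and let $\cL = \ft(R^{Q_0})$. This has dimension $g+1$, and $p \ne 0$ on it. Let $\cL^*$ be as in Corollary \ref{avoid}. Choose a linear map $j : \cL \to \ft(R_p) \oplus k^{Q_0}$ whose first component is an isomorphism onto $\cL^*$ preserving the form $p$, and whose other components are all non-zero. Then $j - \iota$ takes values in the kernel of $p$. So we can write $j - \iota = \sum \lambda_n \otimes \xi_n$, where the $\lambda_n$ are a basis of $\cL^\vee$ and the $\xi_n$ are killed by $p$.

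Apply Proposition \ref{move} to each pair $(\lambda_n, \xi_n)$ in turn, extending $\xi_n$ by zero at the primes already added. We obtain a good set $Q$ such that $\ft(R^Q)$ maps isomorphically onto $\cL^*$, and every $b_\fq$ with $\fq \in Q$ is non-zero on $\ft(R^Q)$. Further applications with $\xi = 0$ give infinitely many such sets.

The map $R_p \to R^Q$ is surjective, since it is injective on tangent spaces. Every point of $R^Q$ therefore gives a point of $R_p$ with direction in $\cL^* \otimes \overline k$. This proves (2).

The element $b = \prod_{\fq \in Q} b_\fq$ is non-zero in the domain $R^Q$. Since $a_\fq b_\fq = 0$, we have $R_{S \cup Q}[1/b] = R^Q[1/b]$, which proves (1). Finally, $b$ vanishes at every geometric point of $R_{S \cup Q}$, but not at every point.
\end{proof}

For totally real $F$ and totally odd $\overline r$ we would have $g = 2d$. The dimension count in Corollary \ref{avoid} then fails by exactly one, in agreement with the known density theorems.

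\section{Existence of residual representations}

We still have to show that the assumption can be satisfied. The delicate point is to combine a large field of definition with non-splitness at $p$.

\begin{proposition} \label{exist}
Let $F$ be a number field which is not totally real. For infinitely many primes $p$, there is a modular representation $\overline\rho : G_\QQ \to \GL_2(\overline\FF_p)$ whose projectivisation, restricted to $G_F$, satisfies the assumption of the previous section for some $k$.
\end{proposition}

\begin{proof}
Choose primes $\nu \ge 24d + 5$ and $\ell \equiv 1 \bmod \nu$, both unramified in $F$, and a character $\chi$ mod $\ell$ of order $\nu$. For large $p$, put $w = p - 5$ and fix a prime of $\overline\QQ$ above $p$. We consider the semisimple residual representations $\overline\rho$ of the eigenforms in $S_w(\Gamma_0(\ell), \chi)$. Call $\overline\rho$ \emph{exceptional} unless it is irreducible and its restriction to $G_{\QQ_p}$ is reducible and non-split.

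We claim that the Hecke eigenvalues $a_n$ of an exceptional form, for $n$ prime to $p\ell$, are congruent to one of a finite set $\mathcal{E}$ of sequences of algebraic numbers, independent of $p$. We use \cite[Theorems 2.5, 2.6, 4.5]{edixhoven}. If $\overline\rho$ is irreducible at $p$, then $\overline\rho \otimes \omega^{2-w}$ arises from an eigenform $\sum a'_nq^n$ of weight $p + 3 - w = 8$ on $\Gamma_1(\ell)$, and $a_n \equiv n^{-6}a'_n$. If $\overline\rho$ is irreducible and split at $p$, then $\overline\rho \otimes \omega^{1-w}$ arises in weight $p + 1 - w = 6$, and $a_n \equiv n^{-5}a'_n$. If $\overline\rho$ is reducible, then $a_n \equiv \sum_{m \mid n} \psi_1(m)\psi_2(n/m)m^{-5}$ for some characters $\psi_1, \psi_2$ mod $\ell$. This proves the claim.

For $n$ prime to $\ell$, the Eichler--Selberg formula \cite[Theorem 2.2]{schoof} reads
\begin{multline*}
\tr T_n = \tfrac{(w-1)(\ell+1)}{12}\chi(\sqrt n)\,n^{w/2-1} - \tfrac12\sum_{m \mid n}\min(m, \tfrac nm)^{w-1}\bigl(\chi(m) + \chi(\tfrac nm)\bigr) \\
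- \tfrac12\sum_{a^2 < 4n}\frac{\gamma^{w-1} - \overline\gamma^{w-1}}{\gamma - \overline\gamma}\,C(a,n).
\end{multline*}
The first term is omitted unless $n$ is a square, $\gamma$ is a root of $X^2 - aX + n$, and $C(a,n)$ is independent of $w$. If $4n - a^2$ is a prime $s > \ell$, then $C(a,n) = h(-s)\sum\chi(x)$, where $h(-s)$ is the class number and $x$ runs over the roots of $X^2 - aX + n$ mod $\ell$. For fixed $n$ and large $p$, the first two terms are congruent to numbers independent of $p$. Also $\gamma^{w-1}$ is congruent to $\gamma^{-5}$ if $p$ splits in $\QQ(\gamma)$, and to $\overline\gamma\gamma^{-6}$ if $p$ is inert. The two resulting values of the fraction differ by $\gamma^{-6} + \overline\gamma^{-6}$.

Choose $M > |\mathcal{E}|$ and primes $\ell < s_1 < \dots < s_M$, unramified in $F$ and congruent to $3$ mod $4$, such that $-s_i$ is a square mod $\ell$ other than $1$. Then $n_i = (s_i+1)/4$ is prime to $\ell$. Let $\tilde F$ be the Galois closure of $F$. Let $L$ be the compositum of $\tilde F(\mu_\nu)$ and all imaginary quadratic fields whose discriminant has absolute value at most $4n_M$. Choose $\theta_0 \in \Gal(L/\QQ)$ which is trivial on $\tilde F$ and generates $\Gal(\QQ(\mu_\nu)/\QQ)$. Let $\theta_i$ be the product of $\theta_0$ with the generator of the inertia group at $s_i$, which has order $2$.

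For large $p$ with Frobenius $\theta_i$, the traces $\tr T_n$, for $n \le n_M$ prime to $\ell$, are congruent to the entries of a vector $v_i$ independent of $p$. A term $(a,n)$ can contribute to $v_i - v_0$ only if $s_i$ divides $4n - a^2$. So $v_i - v_0$ vanishes for $n < n_i$. At $n = n_i$ only $a = \pm1$ contribute, and the value is
\[ \pm h(-s_i)\,(\chi(x_1) + \chi(x_2))\,(\gamma^{-6} + \overline\gamma^{-6}), \]
where $x_1, x_2$ are the two roots of $X^2 - X + n_i$ mod $\ell$. This is non-zero, because $\chi$ has odd order and the only roots of unity in $\QQ(\sqrt{-s_i})$ are $\pm1$. The $M$ vectors $v_i - v_0$ are therefore linearly independent. Hence some $v_i$ lies outside the span of $\mathcal{E}$, and this remains true mod $p$ for all large $p$. The trace is a sum of systems of eigenvalues. So for every large $p$ with Frobenius $\theta_i$, some $\overline\rho$ is not exceptional.

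Such a $p$ splits completely in $F$. The representation $\overline\rho$ is generic at $p$, with $c = w - 1 = p - 6$. It is irreducible and its image has order divisible by $p$. By Dickson's theorem its projective image is conjugate to $\PSL_2(k)$ or $\PGL_2(k)$ for some $k$. The unique line fixed by $G_{\QQ_p}$ is then defined over $k$, which gives (3). Inertia at $\ell$ has projective image of order $\nu$, so $\nu$ divides $|k|^2 - 1$. Since $p$ is a primitive root mod $\nu$, we get $[k : \FF_p] \ge (\nu-1)/2 \ge 12d + 2$. For large $p$ the simple group $\PSL_2(k)$ still lies in the image of $G_{\tilde F}$, which gives (2). For $v \mid \ell$, the inertia invariants of $\Ad(1)$ form a line with character $\omega$, which is non-trivial on $G_v$ once $p > \ell^d$. So (4) holds by local duality.
\end{proof}

Since $p$ is odd, the deformation ring of a representation into $\GL_2$ is the completed tensor product of that of its projectivisation and that of its determinant. Combining Proposition \ref{exist} with Theorem \ref{global}, we obtain the following.

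\begin{theorem} \label{final}
Let $F$ be any number field which is not totally real. For infinitely many $p$, there are an absolutely irreducible representation $\overline\rho : G_F \to \GL_2(\overline\FF_p)$, odd at all real places, and a finite set of places $T$, with the following property. The space of all deformations of $\overline\rho$ unramified outside $T$ has an irreducible component, flat over $\ZZ_p$, no point of which is de Rham at all places above $p$, even up to twist. In particular, the geometric points of this space are dense neither in the formal nor in the rigid Zariski topology.
\end{theorem}

\begin{remark}
The closest earlier work is that of Calegari and Mazur \cite[Theorem 7.1]{calegari-mazur}, who used auxiliary primes to make a nearly ordinary deformation space over an imaginary quadratic field transverse to the parallel weights. Loeffler \cite{loeffler} pointed out that this controls only points of bounded conductor, and so does not settle formal density; for $\GL_1$, he showed that formal density can hold when rigid density fails. Serban \cite{serban} proved finiteness of classical points on certain Bianchi Hida families, using a Manin--Mumford theorem for formal tori. Childers \cite{childers} extended the sparsity result of Calegari and Mazur to other groups over CM fields. These arguments all work by constraining weights. On the unrestricted space the Sen weights are unbounded functions, and Theorem \ref{local} takes their place. It also covers points of infinite slope, and points with non-parallel weights. Deformation spaces without geometric points were found by Calegari \cite{calegari} for \emph{even} representations of $G_\QQ$, by means of potential automorphy. That obstruction is not available here, since our $\overline\rho$ is the restriction of a modular representation.
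\end{remark}

\begin{remark}
Several of the tools are borrowed. Lemma \ref{mult} is a small part of the socle filtrations computed by Morra \cite{morra}. The use of multiplicity one to find relations in the graded Iwasawa algebra, as in Proposition \ref{iwahori}, follows Breuil, Herzig, Hu, Morra and Schraen \cite{bhhms}. The norms in Lemma \ref{norm} are modelled on those of Schneider and Teitelbaum \cite{schneider-teitelbaum}. The idea of adding Steinberg primes two at a time is due to Ramakrishna, and to Khare, Larsen and Ramakrishna \cite{klr}; the proof of Proposition \ref{move} replaces their density argument by a finite choice.
\end{remark}

\begin{remark}
Whenever the Galois representation of a cohomological cusp form is known to be de Rham (see \cite{acampo} for CM fields), Theorem \ref{global} shows that it cannot give a point of $R^Q$. So raising the level at all the primes of $Q$ is impossible for such forms, in every weight and at every level at $p$. The expected equality of $R_T$ with a completed Hecke algebra (see \cite{gee-newton}) predicts that $\Spec R^Q$ nevertheless occurs in completed cohomology. We have not proved this. Nor do we prove the conjecture of Calegari and Mazur that \emph{every} family with dense classical points comes from base change or from CM forms: our method is of first order, and says nothing about a component whose tangent space meets the cone of de Rham directions.
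\end{remark}

\end{document}
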